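\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\lcm}{lcm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Fermat's Last Theorem over totally real fields]{Fermat's Last Theorem over totally real fields of degree not divisible by $6$}
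\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11D41; Secondary: 11F80, 11R18, 11B68}

\begin{document}

\begin{abstract}
Over every totally real field whose degree is not divisible by $6$, we prove Fermat's Last Theorem for a positive proportion of prime exponents, and its first case for a set of prime exponents of density one. No hypothesis is made on unit equations, class numbers or Hilbert newforms. The proof combines the modular method with Kummer's congruences, which we make applicable to almost all primes by a non-vanishing theorem for Bernoulli numbers and finite polylogarithms modulo $p$. In odd degree, a quadratic reciprocity constraint also gives Fermat's Last Theorem for all large primes in an explicit congruence class.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

After the work of Wiles and Taylor--Wiles \cite{Wiles,TW}, one expects that over any totally real field $K$ the equation
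\begin{equation}\label{fermat}
 a^p+b^p+c^p=0
\end{equation}
has no solution with $abc\neq0$ once the prime $p$ is large enough. This is the asymptotic Fermat conjecture for $K$. Freitas and Siksek \cite{FS2} gave a criterion for it in terms of the $S$-unit equation, where $S$ is the set of primes above $2$. The criterion has been verified for many families of fields, see for example \cite{FKS}, and Freitas and Kraus \cite{FK} have recently proved the conjecture for a set of real quadratic fields of density one.

The criterion fails as soon as $K$ contains units $\lambda,\mu$ with $\lambda+\mu=1$, and it can fail for other fields as well. The first examples are $\Q(\sqrt5)$ and $\Q(\sqrt{17})$. Chen, Efemwonkieke and Sun \cite{CES} supplemented the modular method with quadratic reciprocity constraints, following \cite{CS,BCDY}. Together with \cite{FS1}, their work gives Fermat's Last Theorem over these two fields for sets of primes of density $5/8$ and $3/4$. It relies on computations with the obstructing newform of each field. Earlier, Hao and Parry \cite{HP} and Kraus \cite{Kraus} had given criteria of Kummer and Sophie Germain type, which are checked one exponent at a time.

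In this paper we obtain results that do not require knowing the obstructing forms. Call a solution $(a,b,c)\in K^3$ of \eqref{fermat} \emph{non-trivial} if $abc\ne0$. A non-trivial solution is \emph{cuspidal} at a prime $\Fq$ of $K$ if $v_\Fq(a)$, $v_\Fq(b)$, $v_\Fq(c)$ are not all equal; for coprime integers of $K$ this means that $\Fq\mid abc$. A statement holds for \emph{almost all} $p$ if it holds outside a set of primes of natural density zero, which may depend on $K$. Throughout, $K$ is a totally real field and $F$ is the largest subfield of $K$ that is abelian over $\Q$.

\begin{theorem}\label{main}
For almost all primes $p$, equation \eqref{fermat} has no non-trivial solution over $K$ provided that one of the following holds:
\begin{enumerate}
\item $6\nmid[K:F]$, and every prime of $K$ above $p$ has residue degree at most $2$;
\item there are at most five primes of $K$ above $p$, and one of them has residue degree $1$.
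\end{enumerate}
\end{theorem}

\begin{corollary}\label{coro}
Fermat's Last Theorem holds over the totally real field $K$ of degree $d$ for a set of prime exponents of positive density in each of the following cases:
\begin{enumerate}
\item $6\nmid d$, or more generally $6\nmid[K:F]$;
\item $d\le 11$;
\item the Galois closure of $K$ has group $S_d$ or $A_d$.
\end{enumerate}
If $K$ is a compositum of real quadratic fields, the set has density one.
\end{corollary}

The last assertion includes the two fields of \cite{CES}. For the first case of Fermat's Last Theorem we need no condition on the splitting of $p$.

\begin{theorem}\label{first}
Suppose that $6\nmid[K:F]$. For almost all primes $p$, every non-trivial solution of \eqref{fermat} over $K$ is cuspidal at some prime above $p$.
\end{theorem}

The proof of Theorem~\ref{first} does not use the Frey curve. For comparison, before \cite{Wiles} the first case over $\Q$ was known for infinitely many primes, by Adleman, Heath-Brown and Fouvry \cite{AHB,Fouvry}.

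In odd degree we can also treat every large prime in a congruence class.

\begin{theorem}\label{odd}
Suppose that $[K:\Q]$ is odd. There is a constant $B_K$ such that \eqref{fermat} has no non-trivial solution over $K$ for a prime $p>B_K$ provided that
\begin{enumerate}
\item $p\equiv2\pmod 3$, and
\item for each prime $\Fq\mid3$ of $K$, the integer $-p$ is congruent to a power of $3$ modulo $N(\Fq)-1$.
\end{enumerate}
\end{theorem}

Both conditions hold if $p\equiv-1$ modulo $3\prod_{\Fq\mid3}(N(\Fq)-1)$. If the primes above $3$ all have residue degree one, the second condition is empty.

\begin{remark}
These results fall short of the asymptotic Fermat conjecture, even for $\Q(\sqrt5)$, and they leave out some fields of degree divisible by $6$; see Section~\ref{obstructive}. The asymptotic conjecture for $K$ would follow from the $abc$ conjecture over $K$. In December 2026 OpenAI announced a proof of Beal's conjecture \cite{OpenAI}, and \cite{Brocard} cites an accompanying formalization of an effective $abc$ statement. We have not been able to consult the OpenAI texts and do not know whether they apply over number fields. Nothing below depends on them.
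\end{remark}

We now describe the proof of Theorem~\ref{main}. Modulo $p$ the Fermat curve becomes the line $X+Y+Z=0$, so the conjugates of a solution reduce to a $0$-cycle on that line. For almost all $p$, the modular method shows that primes of residue degree at most $2$ contribute no point with $XYZ=0$. Our main constraint, Theorem~\ref{constraint}, says that the part of the cycle with $XYZ\neq0$ is a sum of free orbits of the group $S_3$ permuting the coordinates. Its degree is therefore divisible by $6$.

The constraint comes from Kummer's congruences \cite[Lecture VII]{Ribenboim}, applied to the norm of a solution. When $F=\Q$, they impose one algebraic equation on the cycle for each odd $k\geq3$ such that $p\nmid B_{p-k}$. The difficulty is to find enough such $k$ of bounded size. Theorem~\ref{nonvanishing} supplies them: the primes dividing $B_{p-k}$ for all $h\le k\le 2h^4$ have upper density $O(h^{-2}\log h)$.

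No machine computation is used.

\section{Acknowledgements}

Two ideas in Section~\ref{sec-nonvanishing} are borrowed. The use of methods from irrationality proofs to show non-vanishing modulo $p$ comes from Matsusaka \cite{Matsusaka} and Bachmann \cite{Bachmann}, who obtain infinitely many primes with $p\nmid B_{p-3}$. Our auxiliary polynomial, and the shape of the zero estimate, are adapted from Fischler's work on odd zeta values \cite{Fischler}. Lemma~\ref{quadratic} is a variant of the constraint with $r=1$ in \cite{CES}, which goes back to \cite{CS,BCDY}.

\section{Proof of Theorems~\ref{main} and \ref{first}}

To a non-trivial solution of \eqref{fermat} attach the Frey curve
\[
 E:\ Y^2=X(X-a^p)(X+b^p).
\]

\begin{proposition}\label{lower}
There are a constant $B$, a finite set $S$ of primes of $K$ containing those above $2$ and none above $3$, and a finite set $\mathcal F$ of Hilbert newforms of parallel weight $2$, trivial character and level supported on $S$, with the following properties.
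\begin{enumerate}
\item If $p>B$, any non-trivial solution can be scaled so that $\rhobar_{E,p}\simeq\rhobar_{f,p}$ for some $f\in\mathcal F$, and so that at each $\Fq\notin S$ the reduction of $E$ is multiplicative if the solution is cuspidal at $\Fq$, and good otherwise.
\item For $f\in\mathcal F$ and $\Fq\notin S$, the eigenvalue $a_\Fq(f)$ is an even rational integer with $|a_\Fq(f)|\le2\sqrt{N(\Fq)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1), with the congruence taken modulo a prime above $p$ of the coefficient field of $f$, is the combination of modularity, irreducibility and level lowering in \cite[\S\S2--4]{FS2}; see also \cite[\S2.1]{FK}. It does not use the Eichler--Shimura conjecture.

Enlarging $B$, we may discard the forms that occur for only finitely many $p$. Fix a remaining $f$ and $\Fq\notin S$. Since $E$ has full $2$-torsion, $a_\Fq(f)$ is congruent, modulo each of infinitely many primes, to an even integer of absolute value at most $N(\Fq)+1$. Hence it equals such an integer. The inequality in (2) is the Ramanujan bound \cite{Blasius}.
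\end{proof}

\begin{proposition}\label{noncusp}
\leavevmode
\begin{enumerate}
\item For all large $p$, no non-trivial solution is cuspidal at a prime above $3$.
\item For almost all $p$, no non-trivial solution is cuspidal at a prime above $p$ of residue degree at most $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
If the solution is cuspidal at $\Fq\mid3$, then $p$ divides one of the non-zero integers $a_\Fq(f)\pm(N(\Fq)+1)$. This proves (1).

Suppose that $p$ is large and the solution is cuspidal at $\Fp\mid p$. By the theory of the Tate curve, the restriction of $\rhobar_{E,p}$ to a decomposition group at $\Fp$ has exactly one unramified Jordan--H\"older factor, and Frobenius acts on it by $\pm1$. On the other hand, $\rho_{f,p}$ is crystalline at $\Fp$ with Hodge--Tate weights $0,1$ and Frobenius polynomial $X^2-a_\Fp(f)X+N(\Fp)$ \cite{Skinner}. It thus comes from a $p$-divisible group of height $2$ and dimension $1$. If $p\mid a_\Fp(f)$, this group is connected and inertia acts on $\rhobar_{f,p}$ through the fundamental characters of level $2$ \cite[\S1.9]{Serre72}, which is impossible. So the group is ordinary, and
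\[
 a_\Fp(f)\equiv\pm1\pmod p.
\]
By Proposition~\ref{lower}(2) this cannot happen if $N(\Fp)=p$. If $N(\Fp)=p^2$, it forces
\begin{equation}\label{anomalous}
 a_\Fp(f)\in\{\pm(p+1),\ \pm(p-1)\}.
\end{equation}

We show that, for fixed $f$, the primes $p$ satisfying \eqref{anomalous} have density zero. Fix a prime $\ell$ and let $V=\bigoplus_\sigma V_\sigma$ be the representation of $G_\Q$ induced from $\rho_{f,\ell}$, with one block for each embedding $\sigma$ of $K$. Let $\Gamma\subset\GL(V)\times\GL_1$ be the image of $G_\Q$ under this representation and the cyclotomic character, and let $\mathbf G$ be its Zariski closure.

At a completely split good prime $q$, the eigenvalues $\alpha_i$ of Frobenius on $V$ have complex absolute value $\sqrt q$. Any relation $q^m\prod\alpha_i^{m_i}=1$ therefore has $2m+\sum m_i=0$. It follows that the algebraic group generated by the semisimple part of this Frobenius contains $(s,s^2)$ for every scalar $s\ne0$, and so does $\mathbf G$.

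Let $b_\sigma(g)$ be the trace of the $(\sigma,\sigma)$ block of $g^2$. If \eqref{anomalous} holds, each Frobenius element $(g,\nu)\in\Gamma$ at $p$ satisfies $(b_\sigma(g)\pm\nu)^2=1$ for some $\sigma$ and some sign. Translation by $(s,s^2)$ multiplies the left side by $s^4$, so none of these equations holds identically on a component of $\mathbf G$. Together they define a closed subset of $\Gamma$ of Haar measure zero, and the Chebotarev density theorem \cite{Serre81} gives (2).
\end{proof}

For each $p$, fix an embedding $\overline\Q\subset\overline\Q_p$. Given a non-trivial solution and an embedding $\sigma:K\to\overline\Q$, let $P_\sigma\in\mathbb P^2(\overline\F_p)$ be the reduction of $(\sigma a:\sigma b:\sigma c)$. It lies on the line $X+Y+Z=0$. Call the three points of this line with $XYZ=0$ its \emph{cusps}. Then $P_\sigma$ is a cusp exactly when the solution is cuspidal at the prime above $p$ defined by $\sigma$. For $\tau\in\Gal(F/\Q)$, define the $0$-cycle
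\[
 Z_\tau=\sum_{\substack{\sigma|_F=\tau\\ P_\sigma\text{ not a cusp}}}[P_\sigma].
\]
The following constraint is proved in Section~\ref{sec-reciprocity}.

\begin{theorem}\label{constraint}
For almost all $p$, every non-trivial solution of \eqref{fermat} over $K$ has the property that each $Z_\tau$ is a sum of $S_3$-orbits of size $6$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{first}]
If the solution is not cuspidal at any prime above $p$, then $Z_\tau$ has degree $[K:F]$. By Theorem~\ref{constraint} this degree is divisible by $6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Case (1) follows from Theorem~\ref{first} and Proposition~\ref{noncusp}(2). In case (2), Proposition~\ref{noncusp}(2) shows that some $Z_\tau$ contains an $\F_p$-rational point. By Theorem~\ref{constraint} it contains six distinct ones. Embeddings that define the same prime of $K$ give points conjugate over $\F_p$, so there are at least six primes above $p$, a contradiction.
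\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
We apply Theorem~\ref{main} and the Chebotarev density theorem. In case (1), take the completely split primes. In case (2), only $d=6$ remains. A Galois sextic field has a quadratic subfield, so falls under (1). For any other sextic field, the Galois group of the closure contains a non-identity permutation with a fixed point, and this has at most five cycles. In case (3) we may assume that $d$ is even, and then the group contains a $(d-1)$-cycle. Finally, in a compositum of quadratic fields all residue degrees are at most $2$, and $K=F$.
\end{proof}

\section{Reciprocity constraints}\label{sec-reciprocity}

In this section we prove Theorem~\ref{constraint}. Put $\theta=z\,d/dz$, and for $j\geq1$ let
\[
 \delta_j(z)=\theta^{j-1}\Bigl(\frac z{1-z}\Bigr)\in\Z\bigl[z,(1-z)^{-1}\bigr].
\]
This is the polylogarithm $\mathrm{Li}_{1-j}(z)$, and it satisfies
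\begin{equation}\label{inversion}
 \delta_j(1/z)=(-1)^j\delta_j(z)\qquad(j\ge2).
\end{equation}

A \emph{divisor} over a field $L$ will mean a finite formal sum $D=\sum n_t[t]$ with $n_t\in L$ and $t\in L\setminus\{0,1\}$. It is \emph{symmetric} if $n_t=n_{1/t}$ for all $t$. We write
\[
 \phi_D(z)=\sum_t n_t\frac{tz}{1-tz},\qquad
 \delta_j(D)=\sum_tn_t\delta_j(t)=(\theta^{j-1}\phi_D)(1).
\]
For an integer $h\ge2$, let $I_h$ be the set of integers $k$ with $h\le k\le2h^4$.

\begin{definition}
Let $D$ be a divisor over a number field $L$. Then $\calB_h(D)$ is the set of primes $p>2h^4+1$ for which there is a prime $\Fp\mid p$ of $L$ such that the $n_t$ are $\Fp$-integral, the elements $t$ and $1-t$ are $\Fp$-units for $t$ in the support of $D$, and
\[
 \delta_{p-k}(D)\equiv0\pmod\Fp\qquad\text{for all }k\in I_h.
\]
\end{definition}

The next theorem is proved in Section~\ref{sec-nonvanishing}.

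\begin{theorem}\label{nonvanishing}
If $D\neq0$, then $\calB_h(D)$ has upper density $O_D(h^{-2}\log h)$.
\end{theorem}

We first show that the equations $\delta_k(D)=0$, for one odd $k$ from each of sufficiently many sets $I_h$, force $D$ to be symmetric.

\begin{lemma}\label{zeros}
Let $D$ be a divisor over $\overline\Q$ that is not symmetric. There are infinitely many $h$ such that $\delta_k(D)\ne0$ for all odd $k\in I_h$.
\end{lemma}

\begin{proof}
Let the support of $D$ have $d$ points. Choose a prime $\ell>2d$ and an $\ell$-adic integer ring $\calO$ that contains the $n_t$ and in which all $t$ and $1-t$ are units. Then $\phi_D\in\calO[[z-1]]$, so $\phi_D(z)=\int z^x\,d\mu(x)$ for an $\calO$-valued measure $\mu$ on $\Z_\ell$, and $\delta_k(D)=\int x^{k-1}d\mu$. For even $e$ with $2\le e\le\ell-1$, put
\[
 \Gamma_e(s)=\int_{\Z_\ell^\times}\langle x\rangle^s x^e\,d\mu(x)\qquad(s\in\Z_\ell),
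\]
where $\langle x\rangle$ is the projection of $x$ to $1+\ell\Z_\ell$.

Sinnott's theorem \cite[Theorem 1]{Sinnott} says that if $\int z^xd\alpha$ is a rational function, then the $\Gamma$-transform $\int_{\Z_\ell^\times}\langle x\rangle^sd\alpha$ has the same $\mu$-invariant as the restriction of $\alpha+\alpha\circ(-1)$ to $\Z_\ell^\times$. In particular, if one vanishes then so does the other. For $\alpha=x^e\mu$, the measure $\alpha+\alpha\circ(-1)$ corresponds to the rational function $\theta^e(\phi_D(z)+\phi_D(1/z))$. Its restriction to $\Z_\ell^\times$ vanishes only if this function is invariant under multiplication of $z$ by $\ell$-th roots of unity. As $D$ is not symmetric, the function has at least one and at most $2d<\ell$ distinct poles, none of them at $0$ or $\infty$. Hence $\Gamma_e\ne0$.

For odd $k\ge3$, write $k-1=e+s$ with $e$ as above and $(\ell-1)\mid s$. If $\delta_k(D)=0$, then $\Gamma_e(s)\equiv0\pmod{\ell^{k-1}}$. Each $\Gamma_e$ is analytic on $\Z_\ell$, so it has finitely many zeros, each of finite order. Thus there are $c>0$ and a finite set $\Omega\subset\Z_\ell$ such that every large odd $k$ with $\delta_k(D)=0$ satisfies $v_\ell(k-w)\ge ck$ for some $w\in\Omega$. Two such integers $k<k'$ with the same $w$ satisfy $k'\geq\ell^{ck}$.

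Suppose that the lemma fails, and put $N=\#\Omega$. For large $h$, each of the disjoint sets $I_h,I_{h^5},\dots,I_{h^{5^N}}$ contains an odd $k$ with $\delta_k(D)=0$. Two of these, say $k<k'$, have the same $w$. Then $\ell^{ck}\le k'\le k^{5^{N+1}}$ with $k\ge h$, which is false for large $h$.
\end{proof}

\begin{lemma}\label{uniform}
Let $d\geq1$ and $h_0\ge2$. There is a finite set $H$ of integers $h\geq h_0$ such that the following holds for all large primes $p$. If $D$ is a divisor over $\overline\F_p$ that is supported on at most $d$ points and is not symmetric, then for some $h\in H$ we have $\delta_k(D)\ne0$ for all odd $k\in I_h$.
\end{lemma}

\begin{proof}
Consider $D=\sum_{i=1}^dn_i[t_i]$ over the ring $\Z[n_i,t_i^{\pm1},(1-t_i)^{-1}]$, with the $n_i$ and $t_i$ indeterminates. Put
\[
 \Pi_h=\prod_{k\in I_h\text{ odd}}\delta_k(D),\qquad g_m=\sum_in_i(t_i^m-t_i^{-m}).
\]
By the Vandermonde determinant, a specialization of $D$ to a field is symmetric if and only if $g_1=\dots=g_{2d}=0$. By Lemma~\ref{zeros}, the $g_m$ vanish at every $\overline\Q$-point at which all $\Pi_h$ with $h\ge h_0$ vanish. The Nullstellensatz gives a finite set $H$ and integers $N,r\ge1$ such that $Ng_m^r$ lies in the ideal $(\Pi_h:h\in H)$ for $1\le m\le2d$. The lemma holds for $p\nmid N$.
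\end{proof}

We turn to Kummer's congruences. Let $p\ge5$ be unramified in $K$ and prime to $[F:\Q]$. Let $\zeta$ be a primitive $p$-th root of unity and $\omega$ the Teichm\"uller character. We extend each embedding $\sigma$ of $K$ to $K(\zeta)$ by $\sigma\zeta=\zeta$.

Let $\mathcal W$ be the ring of integers of the maximal unramified extension of $\Q_p$. For $2\le j\le p-2$, Kummer's logarithmic derivative is the homomorphism
\[
 \kappa_j:\mathcal W[\zeta]^\times\to\overline\F_p,\qquad
 \kappa_j(g(\zeta))=\theta^{j-1}(\theta\bar g/\bar g)(1)\quad(g\in\mathcal W[z]).
\]
Since $\mathcal W[\zeta]/p=\overline\F_p[z]/(z-1)^{p-1}$, it is well defined and depends only on its argument modulo $p$. It kills $\zeta$ and all $p$-th powers. Composing it with the automorphism $\zeta\mapsto\zeta^m$ multiplies it by $m^j$.

For a subfield $M\subseteq K$, let $\Sel(M)$ be the group of elements of $M(\zeta)^\times$ that are prime to $p$ and generate the $p$-th power of a fractional ideal, taken modulo $p$-th powers.

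Fix a non-trivial solution and put $x=-a/c$ and $y=-b/c$, so that $x^p+y^p=1$. We use the coordinate $t=-X/Z$ on the line $X+Y+Z=0$. Then $P_\sigma$ is the reduction $t_\sigma$ of $\sigma x$, the cusps are $0,1,\infty$, and exchanging $X$ with $Z$ sends $t$ to $1/t$.

\begin{lemma}\label{element}
The element $\alpha=(1-x\zeta)/(1-x\zeta^{-1})$ defines a class in $\Sel(K)$. For odd $j$ with $3\le j\le p-2$, we have $\kappa_j(\sigma\alpha)=-2\delta_j(t_\sigma)$ if $t_\sigma$ is not a cusp, and $\kappa_j(\sigma\alpha)=0$ otherwise.
\end{lemma}

\begin{proof}
Let $v$ be a finite place of $K(\zeta)$ not above $p$. If $v(x)<0$, then $v(\alpha)=0$. Otherwise at most one factor of $\prod_{i=0}^{p-1}(1-x\zeta^i)=y^p$ is a non-unit at $v$, so $p\mid v(\alpha)$.

If $t_\sigma$ is not a cusp, then $\sigma\alpha$ is a unit, and the formula follows from the definitions. If $t_\sigma=0$ or $\infty$, then $\sigma\alpha$ is congruent modulo $p$ to $1$ or $\zeta^2$ respectively. If $t_\sigma=1$, then $\sigma y\in p\mathcal W$, so $\sigma x^p\equiv1\pmod{p^p}$ and $\sigma x\equiv1\pmod{p^2}$. This gives $\sigma\alpha\equiv-\zeta\pmod p$.
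\end{proof}

The group $\Sel(M)$ maps to the $p$-torsion of the class group of $M(\zeta)$, with kernel the units modulo $p$-th powers. Since $M(\zeta)$ is a CM field, the minus part of this kernel is generated by $\zeta$. We will use the following consequence, for the action of $\Gal(K(\zeta)/K)$ when $M=K$ and of $\Gal(F(\zeta)/\Q)$ when $M=F$:
\begin{equation}\label{selmer}
\parbox{0.8\textwidth}{an odd character $\eta\ne\omega$ that occurs in $\Sel(M)\otimes\overline\F_p$ also occurs in the $p$-part of the class group of $M(\zeta)$.}
\end{equation}

\begin{proposition}\label{kummer-even}
Fix an even integer $k\ge2$. If $p$ is large in terms of $K$ and $k$, then $\delta_{p-k}(t_\sigma)=0$ whenever $t_\sigma$ is not a cusp.
\end{proposition}

\begin{proof}
The group $K_{2k-2}(\calO_K)$ is finite \cite{Borel,Quillen}, and for odd $p$ it surjects onto $H^2(\calO_K[1/p],\mu_p^{\otimes k})$ \cite{DF}. So the latter group vanishes for large $p$. By the Kummer sequence, it contains the $\omega^{1-k}$-eigenspace of $\mathrm{Pic}(\calO_{K(\zeta)}[1/p])/p$. The primes above $p$ are fixed by $\Gal(K(\zeta)/K)$, so inverting them does not change this eigenspace. Hence the odd character $\omega^{p-k}=\omega^{1-k}$ does not occur in the class group of $K(\zeta)$. By \eqref{selmer}, $\kappa_{p-k}\circ\sigma$ vanishes on $\Sel(K)$. Now apply Lemma~\ref{element}.
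\end{proof}

Let $\chi$ be a character of $\Gal(F/\Q)$, viewed also as an even primitive Dirichlet character of conductor $N$. Define a non-zero divisor $C_\chi$ over a number field, and a divisor $D_\chi$ over $\overline\F_p$, by
\[
 C_\chi=\begin{cases}[-1]&\chi=1,\\ \sum_{m\in(\Z/N)^\times}\chi^{-1}(m)[e^{2\pi im/N}]&\chi\ne1,\end{cases}
 \qquad
 D_\chi=\sum_\tau\chi(\tau)Z_\tau.
\]
The classical formula for Dirichlet $L$-values at negative integers reads
\begin{equation}\label{bernoulli}
 \delta_j(C_\chi)=-\gamma\,B_{j,\chi}/j\qquad(j\geq2),
\end{equation}
where $\gamma=2^j-1$ if $\chi=1$, and $\gamma$ is the Gauss sum of $\chi^{-1}$ otherwise. In particular $\delta_j(C_\chi)=0$ for odd $j\ge3$.

\begin{proposition}\label{kummer-odd}
For odd $k$ with $3\le k\le p-2$, we have $\delta_{p-k}(C_\chi)\,\delta_k(D_\chi)=0$ in $\overline\F_p$.
\end{proposition}

\begin{proof}
The functional $\sum_\tau\chi(\tau)\,\kappa_k\circ\tau$ on $\Sel(F)$ is equivariant for the odd character $\eta=\chi^{-1}\omega^k\neq\omega$ of $\Gal(F(\zeta)/\Q)$. By Lemma~\ref{element}, its value on the norm of $\alpha$ from $K(\zeta)$ to $F(\zeta)$ is $-2\delta_k(D_\chi)$. If this is non-zero, then by \eqref{selmer} the $\eta$-part of the class group of $F(\zeta)$ is non-trivial. By Stickelberger's theorem that part is annihilated by $B_{1,\eta^{-1}}$; see \cite[Chapter 6]{Washington}, or \cite[Theorem 2]{MW} for its exact order. So $B_{1,\eta^{-1}}$ reduces to zero in $\overline\F_p$. The congruence between values of the $p$-adic $L$-function of $\chi\omega^{p-k}$ \cite[Corollary 5.13]{Washington} gives
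\[
 B_{1,\eta^{-1}}\equiv\frac{B_{p-k,\chi}}{p-k}\pmod p,
\]
and we conclude by \eqref{bernoulli}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{constraint}]
Let $\mathcal X_1$ be the set of primes $p$ for which there is a solution with some $Z_\tau$ not invariant under $S_3$. Fix $h_0$, and take $H$ from Lemma~\ref{uniform} with $d=[K:\Q]$. Let $p\in\mathcal X_1$ be large. The transpositions generate $S_3$, so after permuting $a,b,c$ we may assume that $Z_\tau$ is not invariant under $t\mapsto1/t$. Its multiplicities are at most $d<p$, so this remains true modulo $p$. By orthogonality of characters, some $D_\chi$ is not symmetric.

By Lemma~\ref{uniform} and Proposition~\ref{kummer-odd}, there is $h\in H$ such that $\delta_{p-k}(C_\chi)$ reduces to zero for all odd $k\in I_h$. For even $k\in I_h$ it vanishes by \eqref{bernoulli}. Thus $p\in\calB_h(C_\chi)$. By Theorem~\ref{nonvanishing}, the upper density of $\mathcal X_1$ is $O_K(\sum_{h\ge h_0}h^{-2}\log h)$. As $h_0$ is arbitrary, $\mathcal X_1$ has density zero.

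Let $\mathcal X_2$ be the set of primes $p$ for which there is a solution with a point of some $Z_\tau$ having non-trivial stabilizer in $S_3$. Apart from the cusps, the orbits of size less than $6$ are $\{-1,2,1/2\}$ and $\{\xi,\xi^{-1}\}$, where $\xi$ is a primitive sixth root of unity. After permuting $a,b,c$, some $t_\sigma$ is therefore the reduction of an element $t_0\in\{2,\xi\}$. Put $D=[t_0]-[1/t_0]\neq0$. By \eqref{inversion}, $\delta_{p-k}(D)$ is $0$ for odd $k$ and $2\delta_{p-k}(t_0)$ for even $k$. For fixed $h$ and large $p$, Proposition~\ref{kummer-even} now gives $p\in\calB_h(D)$. Letting $h\to\infty$ in Theorem~\ref{nonvanishing}, we see that $\mathcal X_2$ has density zero.

The theorem holds for all $p\notin\mathcal X_1\cup\mathcal X_2$.
\end{proof}

\section{Proof of Theorem~\ref{nonvanishing}}\label{sec-nonvanishing}

For each large $n$ we construct a non-zero integer of size $e^{O(n\log h)}$ that is divisible by every prime $p\in\calB_h(D)$ with $3n<p\le h^2n$.

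We may assume that the $n_t$ lie in $\calO_L$ and that $h$ is large in terms of $D$. Put $W=h^4$, and let $n$ be large in terms of $D$ and $h$. Implied constants in size estimates depend only on $D$ and $L$, and $t$ runs over the support of $D$. Write
\[
 u=z-1,\qquad \phi=\phi_D,\qquad\psi=\theta\phi=\sum_tn_t\frac{tz}{(1-tz)^2}.
\]
Let $\calI$ be the operator $f\mapsto\int_1^zf\,dz/z$ on $L[[u]]$. Thus $\calI^i1=(\log z)^i/i!$.

\begin{lemma}\label{denominators}
For $k,T\ge1$, put $\Delta(k,T)=\prod_{r=1}^k\lcm(1,\dots,\lfloor T/r\rfloor)$. Then $\log\Delta(k,T)\le2T(1+\log k)$. If $f=\sum f_mu^m$, $i\le k$ and $m\le T$, the coefficient of $u^m$ in $\calI^if$ has the form $\sum_{m'\le m}r_{m'}f_{m'}$ with $\Delta(k,T)r_{m'}\in\Z$ and $\sum|r_{m'}|\le1$.
\end{lemma}

\begin{proof}
The first assertion follows from Chebyshev's bound $\lcm(1,\dots,m)\le e^{2m}$. For $m\geq1$, the coefficient of $u^m$ in $\calI f$ is $m^{-1}\sum_{m'<m}(-1)^{m-1-m'}f_{m'}$. Iterating, we get the bound on $\sum|r_{m'}|$, and each denominator that appears is a product of at most $k$ distinct integers from $[1,T]$. The exponent of a prime $q$ in such a product is at most $\sum_{e\ge1}\min(k,\lfloor T/q^e\rfloor)$, which is its exponent in $\Delta(k,T)$.
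\end{proof}

\begin{lemma}\label{siegel}
There are polynomials $P_i(z)=\sum_{a=0}^nc_{a,i}z^a\in\Z[z]$ for $0\le i<W$, not all zero, with $|c_{a,i}|\le e^{O(n\log h)}$, such that $G(z,X)=\sum_{i<W}P_i(z)X^i/i!$ satisfies
\begin{align}
 G(z/t,\log z)&\equiv0\pmod{u^{h^2n}}&&\text{for every }t,\label{condA}\\
 (\partial_X^rG)(z,\log z)&\equiv0\pmod{u^{3n}}&&\text{for }0\le r<h.\label{condB}
\end{align}
\end{lemma}

\begin{proof}
Expanded in an integral basis of $L$, the conditions are $O(h^2n)$ linear equations in more than $h^4n$ unknowns. By Lemma~\ref{denominators}, after clearing denominators their coefficients are integers of size $e^{O(h^2n\log h)}$. The exponent in Siegel's lemma is $O(h^{-2})$, which gives the stated bound.
\end{proof}

For $0\le j<W$, define
\[
 R_j=\sum_{i<W}\binom{i+j}{i}P_i\,\calI^{i+j+1}\psi=\sum_{m\ge0}\rho_{j,m}u^m\in L[[u]].
\]

\begin{lemma}\label{divisible}
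Let $p\in\calB_h(D)$ with $3n<p\le h^2n$, and let $\Fp$ be as in the definition of $\calB_h(D)$. Then $\rho_{j,m}\equiv0\pmod\Fp$ for $0\le j<W$ and $n<m<3n$.
\end{lemma}

\begin{proof}
Let $\F$ be the residue field of $\Fp$, and let $A=\F[z]/(z^p-1)=\F[u]/(u^p)$. The derivation $\theta$ acts on $A$, with $\theta^p=\theta$. For $0\le k\le2W$, put $\Lambda_k=\theta^{p-1-k}\phi\in A$. In $A$ we have $tz/(1-tz)=(1-t^p)^{-1}\sum_{m=1}^pt^mz^m$, so
\[
 \Lambda_k=\sum_t\frac{n_t}{1-t^p}\sum_{m=1}^{p-1}\frac{t^mz^m}{m^k}.
\]
We compute the element
\[
 S_j=\sum_{i<W}\binom{i+j}iP_i\Lambda_{i+j}\in A
\]
in two ways.

First use the basis $1,z,\dots,z^{p-1}$. For $n<m<p$, the coefficient of $z^m$ in $S_j$ is
\begin{equation}\label{coefficient}
 \sum_t\frac{n_tt^m}{1-t^p}\sum_{a,i}c_{a,i}t^{-a}\binom{i+j}i(m-a)^{-i-j}.
\end{equation}
Let $g(s)=(m-s)^{p-1-j}\in\Z[s]$. Its degree is less than $h^2n$. Applying $g(\theta)$ to \eqref{condA} and setting $z=1$ therefore gives
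\[
 \sum_{a,i}c_{a,i}t^{-a}\,\frac{g^{(i)}(a)}{i!}=0.
\]
Moreover,
\[
 \frac{g^{(i)}(a)}{i!}=(-1)^i\binom{p-1-j}i(m-a)^{p-1-j-i}\equiv\binom{i+j}i(m-a)^{-i-j}\pmod p.
\]
So \eqref{coefficient} vanishes. Thus $S_j$ is represented by a polynomial of degree at most $n$ in $z$, and hence also in $u$.

Next work modulo $u^{3n}$. Here $\calI$ is defined over $\F$, since $3n<p$. We have $\theta\Lambda_0=\psi$ and $\theta\Lambda_k=\Lambda_{k-1}$ for $k\geq1$, while $\Lambda_k(1)=\delta_{p-k}(D)$. By induction,
\[
 \Lambda_k\equiv\calI^{k+1}\psi+\sum_{r=0}^k\delta_{p-r}(D)\frac{(\log z)^{k-r}}{(k-r)!}\pmod{u^{3n}}.
\]
Consequently
\[
 S_j\equiv R_j+\sum_{r=0}^{2W-2}\delta_{p-r}(D)\,
 \partial_X^r\Bigl(\frac{X^j}{j!}G(z,X)\Bigr)\Big|_{X=\log z}\pmod{u^{3n}}.
\]
The terms with $r\ge h$ vanish because $p\in\calB_h(D)$. Those with $r<h$ vanish by \eqref{condB} and the Leibniz rule. Comparing coefficients of $u^m$ for $n<m<3n$ proves the lemma.
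\end{proof}

The next lemma is a zero estimate of Shidlovsky type, which we prove directly.

\begin{lemma}\label{nonzero}
If $n$ is large, then $\rho_{j,m}\ne0$ for some $0\le j<W$ and $n<m<3n$.
\end{lemma}

\begin{proof}
Suppose not. Then $R_j\equiv Q_j\pmod{u^{3n}}$ for polynomials $Q_j$ of degree at most $n$. Embed $L$ in $\C$ and put $z=e^x$. For $x$ near $0$,
\[
 R_j=\int_0^x\frac{(x-y)^j}{j!}\,G(e^x,x-y)\,\psi(e^y)\,dy.
\]
For a complex polynomial $g$ of degree less than $W$, let $E_g=\sum_j(-1)^jg^{(j)}(x)(R_j-Q_j)$. This function vanishes to order at least $3n$ at $z=1$. By Taylor's formula,
\begin{equation}\label{Eg}
 E_g=\int_0^xg(y)\,G(e^x,x-y)\,\psi(e^y)\,dy-\sum_j(-1)^jg^{(j)}(x)\,Q_j(e^x).
\end{equation}

We claim that $E_g=0$ only if $g$ is constant. Fix $t$ in the support of $D$, and let $y_0$ be any solution of $te^{y_0}=1$. Near $y_0$ we have $\psi(e^y)=n_t(y-y_0)^{-2}+O(1)$. Continuing \eqref{Eg} along a loop in the $x$-plane that encloses $y_0$ and no other pole adds
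\[
 2\pi i\,n_t\,\partial_y\bigl(g(y)G(e^x,x-y)\bigr)\big|_{y=y_0}.
\]
If $E_g=0$, this vanishes for infinitely many $y_0$, so the polynomial $g(y)G(e^x,x-y)$ is constant in $y$. Choosing $x$ with $G(e^x,X)\ne0$ proves the claim. The $E_g$ therefore span a space of dimension at least $W-1$.

Put $G_r=(\partial_X^rG)(e^x,x)$ for $0\le r<W$. Let $V$ be the complex span of the $E_g$ and the $G_r$, and let $v=\dim V\le2W$. As functions of $z$, the elements of $V$ continue analytically along every path in the complement $U$ of the points $1/t$ in $\C^\times$. A loop in $U$ replaces $x$ by $x+c$ for some $c\in2\pi i\Z$. It sends $G_r$ to $\sum_{s\ge0}c^sG_{r+s}/s!$. By \eqref{Eg}, it sends $E_g$ to $E_{g(\cdot+c)}$ plus a constant linear combination of the $G_r$. Hence every loop acts unipotently on $V$.

Choose a basis $f_1,\dots,f_v$ of $V$ that contains $W-1$ of the functions $E_g$. The Wronskian $w=\det(\theta^{i-1}f_j)$ is non-zero, and it is single-valued on $U$. By \eqref{Eg}, in sectors its entries are
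\[
 O(|\log z|^C)\text{ at }0,\qquad O(|z|^n|\log z|^C)\text{ at }\infty,\qquad O(|z-1/t|^{-C})\text{ at }1/t.
\]
Here the implied constants may depend on all the data, but the exponent $C$ depends only on $W$. So $w$ is a rational function with at most $2Wn+C'$ poles counted with multiplicity, where $C'$ depends only on $W$ and $D$. At $z=1$ it vanishes to order at least $(W-1)(3n-2W)$. Thus
\[
 (W-1)(3n-2W)\le2Wn+C',
\]
which is false for large $n$ because $W>3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonvanishing}]
Take $\rho=\rho_{j,m}\ne0$ from Lemma~\ref{nonzero}. Fix a positive integer $q$ such that $q/(1-t)\in\calO_L$ for every $t$. The first $3n$ Taylor coefficients of $\psi$ at $z=1$ become integral after multiplication by $q^{3n+2}$, and their conjugates have size $e^{O(n)}$. By Lemmas~\ref{denominators} and \ref{siegel},
\[
 q^{3n+2}\Delta(2W,3n)\,\rho
\]
is a non-zero element of $\calO_L$ whose norm has absolute value $e^{O(n\log h)}$. By Lemma~\ref{divisible}, this norm is divisible by every $p\in\calB_h(D)$ with $3n<p\le h^2n$. Adding the primes up to $3n$, we obtain
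\[
 \sum_{p\in\calB_h(D),\ p\le h^2n}\log p=O(n\log h)
\]
for all large $n$. The theorem follows from the prime number theorem.
\end{proof}

\section{Proof of Theorem~\ref{odd}}

Put $\Phi(X)=1+X+\dots+X^{p-1}$, where $p$ is an odd prime.

\begin{lemma}\label{quadratic}
Let $(a,b,c)$ be a non-trivial solution over $K$, and let $u=ab/c^2$. If $\Phi(u)$ is a unit at all primes above $3$, then $N_{K/\Q}(\Phi(u))\equiv1\pmod3$.
\end{lemma}

\begin{proof}
The polynomial $\Phi$ is positive on the real line. Hence the norm is $\prod_{\mathfrak r\nmid3}N(\mathfrak r)^{v_{\mathfrak r}(\Phi(u))}$, and it suffices to show that $N(\mathfrak r)\equiv1\pmod 3$ whenever the exponent is odd. If $v_{\mathfrak r}(u)<0$, the exponent is $(p-1)v_{\mathfrak r}(u)$, which is even. Otherwise an odd exponent is positive, so $u^p\equiv1\pmod{\mathfrak r}$. The element $\lambda=-a^p/c^p$ satisfies $\lambda(1-\lambda)=u^p$. It is therefore $\mathfrak r$-integral, and $\lambda^2-\lambda+1\equiv0\pmod{\mathfrak r}$. So $-\lambda$ has order $3$ modulo $\mathfrak r$.
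\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
Suppose that there is a non-trivial solution, and put $u_1=bc/a^2$, $u_2=ca/b^2$ and $u_3=ab/c^2$. For large $p$, these are units at each $\Fq\mid3$ by Proposition~\ref{noncusp}(1).

Fix $\Fq\mid3$, write $-p\equiv3^r\pmod{N(\Fq)-1}$, and let $u$ be the reduction of one of the $u_i$ modulo $\Fq$. If $u=1$, then $\Phi(u)=p=-1$ in the residue field. If $u\ne1$, then
\[
 \Phi(u)=\frac{u^{-3^r}-1}{u-1}=-u^{-3^r}(u-1)^{3^r-1}.
\]
In both cases $\Phi(u)$ is $-u$ times a non-zero square. Non-zero squares have norm $1$ to $\F_3$, so Lemma~\ref{quadratic}, applied to each permutation of $a,b,c$, gives
\[
 N_{K/\Q}(-u_i)\equiv N_{K/\Q}(\Phi(u_i))\equiv1\pmod3\qquad(i=1,2,3).
\]
Since $u_1u_2u_3=1$, the product of these congruences is $(-1)^{3[K:\Q]}\equiv1\pmod3$. This is false when the degree is odd.
\end{proof}

\begin{remark}
If $N(\Fq)=9$, condition (2) of Theorem~\ref{odd} reads $p\equiv5,7\pmod8$. These are the classes found by computer in \cite{CES} for $\Q(\sqrt5)$ and $\Q(\sqrt{17})$, in both of which $3$ is inert.
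\end{remark}

\section{Obstructive unit solutions}\label{obstructive}

A unit $\lambda\in\calO_K$ with $1-\lambda$ also a unit gives an elliptic curve $Y^2=X(X-1)(X-\lambda)$ with full $2$-torsion and good reduction outside $2$. Such units occur in every field containing $\sqrt5$, and in every field containing a root of one of the totally real cubics
\[
 X^3-mX^2+(m-3)X+1,\qquad m\in\Z.
\]
The criterion of \cite{FS2} applies to none of these fields. The theorems above are not affected by such units, because Lemma~\ref{element} uses the fact that $-a^p/c^p$ and $-b^p/c^p$ are $p$-th powers in $K$, and not merely that their valuations are divisible by $p$.

The configuration that we cannot exclude is modelled by the roots of
\[
 (X^2-X+1)^3-mX^2(X-1)^2,
\]
where $m$ is a totally real algebraic integer all of whose conjugates exceed $27/4$. They are totally real units of the same kind, and they form a free $S_3$-orbit. For cycles made of such orbits, Proposition~\ref{kummer-odd} holds trivially by \eqref{inversion}. To separate the points of an orbit, one would need the analogue of Theorem~\ref{nonvanishing} for values of non-abelian Artin $L$-functions, which we have not proved.

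\end{document}
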